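\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[A sharp condition for flowing to a round point]{A Sharp Condition for Nonconvex Hypersurfaces to Flow to Round Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hypersurface in $\R^{n+1}$ with $H\langle x,\nu\rangle\ge n-1$ shrinks smoothly to a round point under mean curvature flow, and that the constant $n-1$ is optimal. The condition is pointwise and scale invariant. It allows negative principal curvatures and any number of long spikes, and a variant of it holds on every strictly convex hypersurface. We also find the sharp time after which a mean convex flow must be convex, and the sharp time after which a three-dimensional Ricci flow of positive scalar curvature must have positive Ricci curvature. Both waiting times remain valid through singularities.
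\end{abstract}
\maketitle

\section{Introduction}

Huisken's theorem \cite{Hu84} says that mean curvature flow contracts a closed convex hypersurface to a round point. Without convexity, a neck may pinch first \cite{An92}. Mramor and Payne \cite{MP} asked which nonconvex hypersurfaces still flow to round points, and showed that this class is very large. For instance, it contains spheres with arbitrarily many long spikes. Their examples are built one spike at a time, each thin enough relative to what came before, and the construction does not give a test that can be applied to a given hypersurface.

Several sufficient conditions are known. There are curvature pinching theorems, also in higher codimension \cite{AB,Ch}, but for Euclidean hypersurfaces the quadratic pinching condition of \cite{AB} already implies convexity. It suffices that the tracefree second fundamental form be small in $L^2$ \cite{LS}, or that the hypersurface be almost convex relative to its diameter and curvature \cite[Theorem A.2]{MP}. These two results are perturbative. In $\R^3$, Bernstein and Wang \cite{BW} proved that it suffices for the entropy to be below that of the cylinder.

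Our first theorem gives a sharp pointwise condition in every dimension. Throughout, $n\ge2$ and $M\subset\R^{n+1}$ is a smooth, closed, connected, embedded hypersurface. We write $\nu$ for its outward normal, $A$ for its second fundamental form, $\kappa_1\le\dots\le\kappa_n$ for its principal curvatures, and $H$ for their sum. Its flow is $M_t$, with first singular time $T$. We say that $M$ \emph{flows to a round point} if $M_t$ shrinks to a point as $t\to T$ and converges to a round sphere after rescaling.

\begin{thm}\label{main}
If
\[
H\langle x,\nu\rangle\ge n-1
\]
everywhere on $M$, then $M$ flows to a round point. More generally, this holds if $(H+c\kappa_1)\langle x,\nu\rangle\ge n-1$ on $M$ for some constant $c\ge0$.
\end{thm}

The quantity $H\langle x,\nu\rangle$ equals $n$ on a centered round sphere and $n-1$ on a centered cylinder $S^{n-1}\times\R$. By Minkowski's formula, its average over any $M$ is $n$. Every strictly convex hypersurface enclosing the origin satisfies the second condition for large $c$. So Theorem \ref{main} extends Huisken's theorem, which we use in the last step of the proof.

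We will deduce Theorem \ref{main} from an estimate whose constants do not involve the maximum of the initial curvature.

\begin{thm}\label{estimate}
Let $a,b,c\ge0$, and suppose that $aH+b\langle x,\nu\rangle+c\kappa_1\ge1$ on $M$. Then, for $0\le t<T$,
\begin{equation}\label{est}
\sqrt{1+2t|A|^2}\le(a+2bt)H+b\langle x,\nu\rangle+c\kappa_1\qquad\text{on }M_t.
\end{equation}
If in addition $(n-1)(a+2bT)^2\le2T$, then $M$ flows to a round point.
\end{thm}

Taking only one coefficient to be nonzero gives the next two corollaries. The first says that a neck can pinch neither too early nor too late.

\begin{cor}\label{window}
Suppose that $M$ does not flow to a round point.
\begin{enumerate}
\item If $\langle x,\nu\rangle\ge m>0$ on $M$, then $T>\dfrac{m^2}{2(n-1)}$.
\item If $H\ge H_0>0$ on $M$, then $T<\dfrac{n-1}{2H_0^2}$.
\end{enumerate}
\end{cor}

The second has no curvature hypothesis at all. It places an explicit Lipschitz neighborhood of the round sphere inside its basin of attraction.

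\begin{cor}\label{lipschitz}
If $\min_M\langle x,\nu\rangle\ge\sqrt{1-1/n}\,\max_M|x|$, then $M$ flows to a round point. In particular, this holds for the radial graph of $e^w$ over $S^n$ whenever $w$ is smooth and
\[
e^{2\operatorname{osc}w}\bigl(1+\|\nabla w\|_\infty^2\bigr)\le\frac n{n-1}.
\]
\end{cor}

A single family of examples shows that the constants in Theorem \ref{main} and Corollary \ref{window} cannot be improved.

\begin{thm}\label{sharp}
For every $\epsilon>0$ and $c\ge0$, there is an embedded sphere $M$ with
\[
H\ge n-1-\epsilon,\qquad\langle x,\nu\rangle\ge1-\epsilon,\qquad c\kappa_1\ge-\epsilon,
\]
whose flow does not shrink to a point at time $T$, and for which $|2(n-1)T-1|\le\epsilon$.
\end{thm}

When $H>0$, the estimate survives singularities. Recall that each singular point of the level set flow of a mean convex hypersurface has a \emph{type} $k\in\{1,\dots,n\}$: its tangent flows are shrinking cylinders $S^k\times\R^{n-k}$.

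\begin{thm}\label{weak}
Suppose that $H\ge H_0>0$ on $M$, and that $aH+b\langle x,\nu\rangle\ge1$ on $M$ with $a,b\ge0$. Then \eqref{est} holds, with $c=0$, at every regular point of the level set flow of $M$. If a singularity of type $k$ occurs at time $t$, then
\[
t\le\frac{k}{2H_0^2}\qquad\text{and}\qquad\min_MH\langle x,\nu\rangle\le k.
\]
If also $\langle x,\nu\rangle\ge m>0$ on $M$, then $t\ge m^2/2k$. After time $(n-1)/2H_0^2$, every surviving component is strictly convex and flows to a round point.
\end{thm}

Each of the three bounds on the singularity is an equality for the centered cylinder $S^k\times\R^{n-k}$.

Mramor and Payne also ask about analogues for Ricci flow. They point to the theorem of Bamler and Maximo \cite{BM} that, under a positivity assumption on the curvature operator, flows of almost maximal lifespan are nearly round. In dimension three, our argument gives the exact lifespan that forces a round point, assuming only positive scalar curvature.

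\begin{thm}\label{ricci}
Let $g(t)$, $0\le t<T$, be a maximal Ricci flow on a closed connected three-manifold, with scalar curvature $R\ge R_0>0$ at $t=0$. Then
\begin{equation}\label{ricest}
\frac1R+2t\,\frac{|\Ric|^2}{R^2}\le\frac1{R_0}.
\end{equation}
If $T>1/R_0$, then $\Ric>0$ for $t\ge1/R_0$, and the flow shrinks to a round point. If the manifold is orientable, then, whatever the value of $T$, the singular Ricci flow starting from $g(0)$ has $\Ric>0$ at all points with $t\ge1/R_0$.
\end{thm}

The threshold is sharp, since the standard $S^2\times S^1$ has $T=1/R_0$.

Finally, the hypothesis of Theorem \ref{main} is flexible enough to give spiky spheres like those of \cite[Corollary 1.4]{MP} by a direct computation. Here all the spikes are added at once, and independently of one another.

\begin{cor}\label{spikes}
Let $B_1,\dots,B_N\subset S^n$ be disjoint geodesic balls, and let $L_1,\dots,L_N>1$. There is a smooth function $r\ge1$ on $S^n$, equal to $1$ outside the balls and to $L_i$ at the center of $B_i$, whose radial graph satisfies $H\langle x,\nu\rangle>n-1$. This graph is mean convex and flows to a round point.
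\end{cor}

The proofs are short, and their ingredients have a history. For entire graphs, Ecker and Huisken \cite{EH} bounded $1+2t|A|^2$ in terms of the vertical component of the normal. The computation in Lemma \ref{sub} is essentially theirs. The ratio $|A|^2/H^2$ was used by Huisken \cite{Hu90}. The function $2tH+\langle x,\nu\rangle$ was used for star-shaped flows by Smoczyk \cite{Sm} and Lin \cite{Li}. What we add is the observation that the Ecker--Huisken quantity, compared with these functions, is exact on every cylinder. It therefore determines which cylinders can appear at a given singular time. Choosing the comparison function in terms of the unknown time $T$ then removes $T$ from the hypothesis, and this gives Theorem \ref{main}.

\section{Preliminaries on the Mean Curvature Flow}

Write $p=\langle x,\nu\rangle$. Under the flow $\partial_tx=-H\nu$, we have \cite{Hu84,Sm}
\begin{gather*}
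\heat H=|A|^2H,\qquad\heat p=|A|^2p-2H,\\
\heat|A|^2=2|A|^4-2|\nabla A|^2,\\
\partial_tg_{ij}=-2HA_{ij},\qquad\heat A_{ij}=|A|^2A_{ij}-2HA_{ik}A^k_j.
\end{gather*}
In particular, $H$ and $p+2tH$ solve the linearized equation $\heat u=|A|^2u$. Set
\[
G=\sqrt{1+2t|A|^2},\qquad J=(a+2bt)H+bp+c\kappa_1,
\]
where $a,b,c\ge0$ are constants.

\begin{lem}\label{sub}
The smooth function $G$ satisfies
\[
\heat G\le|A|^2G-\frac{2t|\nabla A|^2}{G^3}.
\]
\end{lem}

\begin{proof}
We have $\heat G^2=2|A|^2G^2-4t|\nabla A|^2$, and hence
\[
\heat G=|A|^2G-\frac{2t|\nabla A|^2-|\nabla G|^2}{G}.
\]
Since $G\nabla G=2t\langle A,\nabla A\rangle$, the Cauchy--Schwarz inequality gives $|\nabla G|^2\le2t|\nabla A|^2(1-G^{-2})$.
\end{proof}

The function $J$ is only Lipschitz when $c>0$, but it still acts as a supersolution.

\begin{lem}\label{compare}
Let $V$ be smooth, with $\heat V\le|A|^2V$ for $t_0\le t<T$. If $V\le J$ at time $t_0$, then $V\le J$ for $t_0\le t<T$.
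\end{lem}

\begin{proof}
Fix $t_1<T$ and $\epsilon>0$, and choose $K$ greater than $|A|^2$ on $[t_0,t_1]$. Suppose that $J-V+\epsilon e^{Kt}$ vanishes for the first time at $(q,s)$, with $s\le t_1$. Let $v$ be a unit eigenvector for $\kappa_1$ at $(q,s)$. Extend it by parallel transport along the $g(s)$-geodesics from $q$, and keep it constant in time.

The smooth function $Z=A(v,v)/g(v,v)$ satisfies $Z\ge\kappa_1$, with equality at $(q,s)$. At that point $\Delta Z=(\Delta A)(v,v)$, and
\[
\partial_tZ=(\Delta A)(v,v)+|A|^2\kappa_1-2H\kappa_1^2+2H\kappa_1^2=\Delta Z+|A|^2Z.
\]
Now $\Phi=(a+2bt)H+bp+cZ-V+\epsilon e^{Kt}$ is nonnegative near $q$ for $t\le s$, and vanishes at $(q,s)$. So $\heat\Phi\le0$ there. On the other hand, the evolution equations give $\heat\Phi\ge(K-|A|^2)\epsilon e^{Ks}>0$ at that point. This contradiction proves the lemma upon letting $\epsilon\to0$.
\end{proof}

We will use two classical theorems on convex hypersurfaces, the first of which was recalled above.

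\begin{thm}[Huisken \cite{Hu84}]\label{huisken}
A closed strictly convex hypersurface flows to a round point.
\end{thm}

\begin{thm}[Hamilton \cite{Ha94}]\label{hamilton}
A complete connected hypersurface in $\R^{n+1}$, $n\ge2$, with $\kappa_1\ge\delta H>0$ for some constant $\delta>0$, is compact.
\end{thm}

Hamilton states this for boundaries of convex regions. By \cite{Sa}, a complete immersed hypersurface with $\kappa_1>0$ is such a boundary.

\section{Proofs of Theorems \ref{main} and \ref{estimate}}

\begin{proof}[Proof of Theorem \ref{estimate}]
At time zero, $G=1\le J$. So \eqref{est} follows from Lemmas \ref{sub} and \ref{compare}. Now assume that $(n-1)(a+2bT)^2\le2T$, and that $M$ is not a round sphere.

\medskip
\noindent\textbf{A strict inequality.}
Let $w$ solve
\[
\heat w=2t|\nabla A|^2G^{-3},\qquad w(\cdot,0)=0.
\]
A closed hypersurface with $\nabla A\equiv0$ is a round sphere, so the source term is not identically zero for small $t>0$. By the strong maximum principle, $w>0$ for $t>0$.

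Lemma \ref{sub} gives $\heat(G+w)\le|A|^2(G+w)$, and so $G+w\le J$ by Lemma \ref{compare}. Thus there is $\epsilon>0$ with $(1+\epsilon)G\le J$ at time $T/2$. Applying Lemma \ref{compare} once more, we get
\begin{equation}\label{strict}
(1+\epsilon)\sqrt{2t}\,|A|\le(a+2bt)H+bp+c\kappa_1\qquad(T/2\le t<T).
\end{equation}

\medskip
\noindent\textbf{Blowing up.}
Choose points $(q_i,t_i)$, with $t_i\to T$, at which
\[
Q_i:=|A|(q_i,t_i)=\max_{t\le t_i}|A|\to\infty.
\]
Rescale parabolically by $Q_i$ about these points. By the derivative estimates for the flow, a subsequence converges smoothly to a complete connected immersed flow $N_s$, $s\le0$. It has $|A|\le1$, with equality at the base point of $N_0$.

Since $|p|\le|x|$ is bounded along the original flow, the term $bp$ disappears when \eqref{strict} is divided by $Q_i$. Hence $N_s$ satisfies
\[
|A|\le\sigma H+c'\kappa_1,\qquad\text{where}\quad\sigma=\frac{a+2bT}{(1+\epsilon)\sqrt{2T}}<\frac1{\sqrt{n-1}},\quad c'=\frac{c}{(1+\epsilon)\sqrt{2T}}.
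\]
The Cauchy--Schwarz inequality applied to $\kappa_2,\dots,\kappa_n$ gives $H\le\kappa_1+\sqrt{n-1}\,|A|$. Therefore
\[
\bigl(1-\sigma\sqrt{n-1}\bigr)|A|\le(\sigma+c')\kappa_1.
\]
The constants $a,b,c$ are not all zero, so $\sigma+c'>0$. We conclude that $\kappa_1\ge\delta|A|$ on $N_s$ for some $\delta>0$.

\medskip
\noindent\textbf{Conclusion.}
In particular, $H\ge0$ on $N_s$, and $H>0$ near the base point. By the strong maximum principle, $H>0$ on all of $N_0$. So $\kappa_1\ge\delta H/\sqrt n>0$ on $N_0$, which is compact by Theorem \ref{hamilton}.

Since $M$ is connected, for large $i$ the whole rescaled hypersurface $M_{t_i}$ is a $C^2$-small graph over $N_0$. It is therefore strictly convex, and Theorem \ref{huisken} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F=H+c\kappa_1$. Since $Fp\ge n-1$, the function $p$ never vanishes. It is positive at the point of $M$ farthest from the origin, so $p>0$ and $F>0$ on $M$. By the arithmetic--geometric mean inequality,
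\[
2TF+p\ge2\sqrt{2TFp}\ge2\sqrt{2(n-1)T}=:\mu.
\]
Thus the first hypothesis of Theorem \ref{estimate} holds with $a=2T/\mu$ and $b=1/\mu$, and with $2Tc/\mu$ in place of $c$. For these values,
\[
(n-1)(a+2bT)^2=\frac{16(n-1)T^2}{\mu^2}=2T.
\]
So $M$ flows to a round point.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

The example is a long dumbbell whose lobes are only slightly wider than its neck. Write $x=(y,z)\in\R^n\times\R$. We first choose $\delta>0$ small, and then $\ell$ large depending on $\delta$ and $c$. Constants $C$ are independent of $\delta$ and $\ell$.

\medskip
\noindent\textbf{Construction.}
Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Take the hypersurface
\[
|y|=r(z):=1+\delta\chi(z/\ell),\qquad|z|\le5\ell,
\]
and close it with two hemispheres of radius $1+\delta$. Smooth the two seams in short intervals. Keep $r$ concave and nonincreasing in $|z|$ there, and change it by at most $\delta$ in $C^1$. Call the result $M$.

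On a hypersurface of revolution,
\[
p=\frac{r-zr'}{\sqrt{1+r'^2}},
\]
and the principal curvatures are $-r''(1+r'^2)^{-3/2}$ and, $n-1$ times, $r^{-1}(1+r'^2)^{-1/2}$. For $|z|\le2\ell$, we have $|zr'|\le C\delta$ and $|r''|\le C\delta/\ell^2$. Elsewhere, $r$ is concave and $zr'\le0$. On the hemispheres, $p\ge1+\delta$ and $H=n/(1+\delta)$. Hence, on all of $M$,
\[
H\ge n-1-C\delta,\qquad p\ge1-C\delta,\qquad\kappa_1\ge-C\delta/\ell^2.
\]
This gives the three pointwise inequalities of the theorem.

\medskip
\noindent\textbf{The neck disappears.}
We use the standard hyperboloid barrier (see \cite{Ec}). Let $\nu_z$ be the last component of $\nu$. On any flow,
\begin{equation}\label{coords}
\heat|y|^2=-2(n-1)-2\nu_z^2,\qquad\heat(z-z_0)^2=-2(1-\nu_z^2).
\end{equation}
Let $\eta=3\delta/\ell^2$. By \eqref{coords}, the function $|y|^2-\eta z^2+2(n-1-\eta)t$ is a subsolution of the heat equation on $M_t$. It is at most $1$ on $M$, and so it remains at most $1$. Therefore $M_t$ misses the hyperplane $\{z=0\}$ whenever
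\[
t>T_1:=\frac1{2(n-1-\eta)}.
\]

\medskip
\noindent\textbf{The lobes survive.}
Let $T_2=\frac{1+\delta}{2(n-1)}$, so that $T_1<T_2\le1$ for large $\ell$. Put $\zeta=z-3\ell$ and
\[
\beta(t)=2\ell^{-2}e^{8t/\delta},\qquad\rho(t)^2=1+2\delta-\bigl(2(n-1)+\delta/2\bigr)t.
\]
On $[0,T_2]$, we have $\rho^2\ge\delta/2$, and also $\beta<\delta/8$ if $\ell$ is large. Define $\Psi=|y|^2+\beta\zeta^2-\rho^2$. At time zero, the solid ellipsoid $\{\Psi\le0\}$ lies strictly inside $M$.

Suppose that $\Psi$ vanishes on $M_t$ for the first time at some $t\le T_2$. At the contact point, $\heat\Psi\le0$ and $\nu$ is parallel to $(y,\beta\zeta)$. By \eqref{coords},
\[
\heat\Psi\ge\frac\delta2+\frac8\delta\beta\zeta^2-2\nu_z^2-2\beta.
\]
If $\beta\zeta^2\ge\rho^2/2$, then $\frac8\delta\beta\zeta^2\ge2\ge2\nu_z^2$. Otherwise $|y|^2>\beta\zeta^2$, and then $\nu_z^2\le\beta^2\zeta^2/|y|^2\le\beta$. In both cases $\heat\Psi\ge\delta/2-4\beta>0$, a contradiction.

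It follows, by symmetry, that $M_t$ encloses both points $(0,\pm3\ell)$ for $t<\min(T,T_2)$. A connected hypersurface that does so must meet $\{z=0\}$. Hence $T\le T_1$, and $M_t$ does not shrink to a point at time $T$.

Finally, Corollary \ref{window}(1), which is deduced from Theorem \ref{estimate} in Section \ref{apps}, gives $2(n-1)T>(1-C\delta)^2$. Together with $T\le T_1$, this completes the proof. \qed

\section{Proof of Theorem \ref{weak}}

We use the following facts about the level set flow of a mean convex hypersurface. Facts (a)--(c) are due to White \cite{Wh00,Wh03} and Haslhofer--Kleiner \cite{HK}. Fact (d) is a recent theorem of Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}, which we use only in this section.

\begin{enumerate}
\item[(a)] On the regular set, $H>0$. If regular points converge to a singular point, then $H\to\infty$ along them. The flows rescaled to have $H=1$ at these points subconverge smoothly, for $t\le0$, to a convex ancient flow with $H>0$.
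\item[(b)] Tangent flows at singular points, and blow-downs of the ancient flows in (a), are shrinking cylinders $S^k\times\R^{n-k}$, $1\le k\le n$, of multiplicity one. The convergence to them is smooth at negative times.
\item[(c)] If $M^j\to M$ in $C^2$, then the flows converge smoothly near every regular point of the flow of $M$ at positive time.
\item[(d)] $M$ is a $C^2$ limit of smooth mean convex hypersurfaces whose flows have only finitely many singular points.
\end{enumerate}

On the regular set, let
\[
\alpha=|A|^2/H^2,\qquad\D=\partial_t-\Delta-2\langle\nabla\log H,\nabla\,\cdot\,\rangle.
\]
If $\heat W\le|A|^2W$, then $\D(W/H)\le0$. Also, $\D\alpha=-2|\nabla(A/H)|^2\le0$ by \cite{Hu90}. The next lemma is a form of the cylindrical estimate. We include its proof because we need it on both sides of the singular time.

\begin{lem}\label{cyl}
If $X$ is a singular point of type $k$, then $\limsup\alpha\le1/k$ along regular points converging to $X$.
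\end{lem}

\begin{proof}
Let $\alpha_*$ be the upper limit, and apply (a) to a sequence realizing it. On the limit flow, $\alpha\le\alpha_*$, with equality at the base point. By the strong maximum principle, $\alpha\equiv\alpha_*$ for $t\le0$. By (b), a blow-down of this flow is a cylinder $S^j\times\R^{n-j}$, and so $\alpha_*=1/j$.

By Huisken's monotonicity formula, the Gaussian area of this cylinder is at most the density at $X$, which is the Gaussian area of $S^k\times\R^{n-k}$. These areas strictly decrease with the dimension of the sphere \cite{St}. Hence $j\ge k$.
\end{proof}

\noindent\textbf{The estimate.}
By (c) and (d), we may assume that there are finitely many singular points. Indeed, the approximating hypersurfaces satisfy the hypothesis after $a$ and $b$ are multiplied by factors tending to $1$. Let $t_1<\dots<t_N$ be the singular times. With $c=0$, define
\[
V=\frac{G-J}{H}=\sqrt{H^{-2}+2t\alpha}-(a+2bt)-\frac{bp}{H}.
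\]
Then $\D V\le0$ by Lemma \ref{sub}, and $V\le0$ for $t<t_1$ by Theorem \ref{estimate}.

Suppose that $V\le0$ at regular points with $t<t_i$. By continuity, the same holds at regular points with $t=t_i$. Let $X$ be a singular point of type $k$ at time $t_i$. By (b), there are regular points at earlier times, converging to $X$, along which $H\to\infty$ and $\alpha\to1/k$. Passing to the limit in $V\le0$ gives
\begin{equation}\label{type}
\sqrt{2t_i/k}\le a+2bt_i.
\end{equation}
By (a), Lemma \ref{cyl} and \eqref{type}, we then have $\limsup V\le0$ along \emph{all} regular points converging to $X$.

Fix $s\in(t_i,t_{i+1})$ and $\epsilon>0$. The part of the flow with $t_i\le t\le s$ is compact, and its only singular points lie at time $t_i$. If $V-\epsilon(t-t_i)$ had a positive supremum there, it would therefore be attained at a regular point with $t>t_i$. At such a point $\D V\ge\epsilon$, which is impossible. So $V\le0$ for $t<t_{i+1}$. The flow is extinct at $t_N$, and \eqref{est} follows by induction.

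\medskip
\noindent\textbf{The consequences.}
Now let $M$ be arbitrary, with a singularity of type $k$ at time $t$. Since \eqref{est} holds at all regular points, the argument for \eqref{type} gives $\sqrt{2t/k}\le a+2bt$ for every admissible pair $(a,b)$.

The pair $(1/H_0,0)$ gives $t\le k/2H_0^2$. If $p\ge m>0$, the pair $(0,1/m)$ gives $t\ge m^2/2k$. If $\gamma=\min_MHp$ is positive, then $2tH+p\ge2\sqrt{2t\gamma}$ on $M$. So $b=1/(2\sqrt{2t\gamma})$ and $a=2tb$ are admissible, and they give $\gamma\le k$.

Finally, let $t>(n-1)/2H_0^2$. All singular points at time $t$ have type $n$, so each is the round extinction of a component. At regular points, \eqref{est} gives
\[
|A|^2\le\frac{H^2}{2tH_0^2}<\frac{H^2}{n-1}.
\]
Since $H\le\kappa_1+\sqrt{n-1}\,|A|$, this forces $\kappa_1>0$. The surviving components are thus smooth and strictly convex, and Theorem \ref{huisken} applies to each of them. \qed

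\section{Proof of Theorem \ref{ricci}}

By the maximum principle, $R\ge R_0$ along the flow. In this section, let
\[
\alpha=|\Ric|^2/R^2,\qquad\D=\partial_t-\Delta-2\langle\nabla\log R,\nabla\,\cdot\,\rangle.
\]
The equation $\heat R=2|\Ric|^2$ gives $\D(1/R)=-2\alpha$. In dimension three, Hamilton's computation \cite[Section 10]{Ha82} gives
\[
\D\alpha=-2\Bigl|\nabla\frac{\Ric}{R}\Bigr|^2-\frac{4P}{R^3},\qquad P=\sum_{\rm cyc}\lambda_1^2(\lambda_1-\lambda_2)(\lambda_1-\lambda_3),
\]
where the $\lambda_i$ are the Ricci eigenvalues. By Schur's inequality with even exponent, $P\ge0$ for all real $\lambda_i$. So $\D\alpha\le0$, and
\[
\D\bigl(1/R+2t\alpha\bigr)\le0.
\]
The maximum principle gives \eqref{ricest}.

For $t\ge1/R_0$, it follows that $\alpha<1/2$. This implies $\Ric>0$: if the least eigenvalue were nonpositive, then the other two would have sum at least $R$, and so $|\Ric|^2\ge R^2/2$. Hamilton's theorem \cite{Ha82} now shows that the flow shrinks to a round point.

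We turn to the singular Ricci flow $\mathcal M$ of Kleiner and Lott \cite{KL}. It is a smooth Ricci flow spacetime whose only boundary is the initial slice. On each $\mathcal M_{\le s}=\{t\le s\}$, the function $R$ is proper and bounded below, and the Hamilton--Ivey pinching estimate holds. Properness gives $R\ge R_0$, as before.

The pinching estimate says that the sectional curvatures are at least $-o(R)$ as $R\to\infty$. Nonnegative sectional curvature implies $\alpha\le1/2$ in dimension three. Hence $\limsup\alpha\le1/2$ at infinity in $\mathcal M_{\le s}$. Let
\[
f=1/R+2\min(t,1/R_0)\,\alpha.
\]
Then $\D f\le0$, where we use the left derivative at $t=1/R_0$. Also, $f\le1/R_0$ initially, and $\limsup f\le1/R_0$ at infinity.

If $f-\epsilon t$ exceeded $1/R_0$ somewhere in $\mathcal M_{\le s}$, it would attain its maximum at a point with $t>0$. There $\D f\ge\epsilon$, a contradiction. So $f\le1/R_0$. For $t\ge1/R_0$, this again gives $\alpha<1/2$, and therefore $\Ric>0$. \qed

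\section{Applications}\label{apps}

\begin{proof}[Proof of Corollary \ref{window}]
Apply Theorem \ref{estimate} with $(a,b,c)=(0,1/m,0)$. Its last hypothesis reads $T\le m^2/2(n-1)$, which proves (1). With $(a,b,c)=(1/H_0,0,0)$, it reads $T\ge(n-1)/2H_0^2$, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{lipschitz}]
Comparison with an enclosing sphere gives $T\le\max_M|x|^2/2n$. With $m=\min_Mp$, the hypothesis then gives $T\le m^2/2(n-1)$, and Corollary \ref{window}(1) applies. For the second statement, note that the radial graph of $e^w$ has $|x|=e^w$ and $p=e^w/\sqrt{1+|\nabla w|^2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spikes}]
The condition $Hp>n-1$ is pointwise and holds on the unit sphere. So it is enough to work in one ball, of radius $\theta_0$, with a prescribed height $L>1$. We may assume that $\theta_0<\pi/2$.

Let $\theta$ be the distance from the center. Take $r=e^{w(\theta)}$, and write $s=-w'$. The formula for the mean curvature of a radial graph gives
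\[
Hp=\frac1{1+s^2}\Bigl(n+\frac{s'}{1+s^2}+(n-1)s\cot\theta\Bigr).
\]
So $Hp>n-1$ is equivalent to
\begin{equation}\label{ode}
-s'<(1+s^2)\bigl(1+(n-1)s(\cot\theta-s)\bigr).
\end{equation}
Put $s=\lambda(\theta)\cot\theta$ with $0\le\lambda<1$. The right side of \eqref{ode} is at least
\[
1+s^2+s(\cot\theta-s)=1+\lambda\cot^2\theta.
\]
The left side equals $\lambda+\lambda\cot^2\theta-\lambda'\cot\theta$. Thus \eqref{ode} holds provided that
\begin{equation}\label{lambda}
\lambda+\max(-\lambda',0)\cot\theta<1.
\end{equation}

Choose a smooth $\lambda$ that vanishes near $0$, increases to a constant $\lambda_0$ by $\theta=\theta_1<\theta_0/2$, equals $\lambda_0$ on $[\theta_1,\theta_0/2]$, and decreases to vanish near $\theta_0$. Then \eqref{lambda} holds for small $\lambda_0$, independently of $\theta_1$. Define
\[
w(\theta)=\int_\theta^{\theta_0}\lambda(\phi)\cot\phi\,d\phi.
\]
Since $\cot\phi$ is not integrable at $0$, we have $w(0)\ge\log L$ for small $\theta_1$. Multiplying $\lambda$ by a constant in $(0,1]$ preserves \eqref{lambda}, so we can arrange that $w(0)=\log L$. The resulting graph is smooth and has $Hp>n-1$ with $p>0$. It is therefore mean convex, and it flows to a round point by Theorem \ref{main}.
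\end{proof}

\section{Concluding Remarks}

Theorem \ref{main} is a sufficient condition with an optimal constant, not a description of the whole basin of attraction. Its hypothesis implies that $M$ is star-shaped and mean convex, while Corollary \ref{lipschitz} requires only the former. Neither result covers arbitrary inward spikes of the kind constructed in \cite{MP}. We also do not claim that the constant in Corollary \ref{lipschitz} is optimal, since it combines Corollary \ref{window} with a crude bound for $T$.

The most direct generalizations of our statements are false. In higher codimension, $H\langle x,\nu\rangle$ becomes $-\langle\vec H,x\rangle$. This equals $n$ on every minimal submanifold of a centered round sphere, and all of these shrink self-similarly. In dimensions four and above, every Einstein metric of positive scalar curvature has the same lifespan as the round sphere of that scalar curvature. It would be interesting to find additional hypotheses under which the cylinder again gives the sharp threshold in these two settings.

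\end{document}
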